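\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\oo}{\infty}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\oline}[1]{\overline{#1}}
\newcommand{\mbf}{\mathbf}
\newcommand{\on}{\operatorname}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The sharp range of Perron's method for pathwise viscosity solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seeger showed that Perron's method solves fully nonlinear parabolic equations with rough noise $\sum_i H^i(Du,x)\cdot dW^i$, provided that a comparison principle holds. We determine when this proviso can be dropped for smooth Hamiltonians with bounded derivatives and no further structure. In one space dimension it can be dropped for every geometric rough path. In higher dimensions it can be dropped for all paths with modulus of continuity $\omega$ if and only if $\int_0 \omega(h)^{-2}\,dh=\oo$. The positive result covers second-order equations driven by multidimensional Brownian motion. When the integral converges, there may be no solution at all, even with a scalar path and smooth data. Comparison also fails for fractional Brownian motion with any Hurst index below $1/2$.
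\end{abstract}

\section{Introduction}

We study the initial value problem
\begin{equation}\label{E:eq}
\begin{split}
&du = F(D^2u,Du,u,x,t)\,dt+\sum_{i=1}^m H^i(Du,x)\cdot dW^i \quad\text{in } \RR^d\times(0,T],\\
&u(\cdot,0)=u_0\quad\text{on }\RR^d,
\end{split}
\end{equation}
where $u_0\in BUC(\RR^d)$, $F$ is degenerate elliptic, the $H^i$ are smooth, and $W:[0,T]\to\RR^m$ is a continuous path, enhanced to a geometric rough path if $m>1$. Solutions are understood in the pathwise viscosity sense of Lions and Souganidis \cite{LS1,LS2,LS3}, which is surveyed in \cite{So}.

Seeger \cite{Se} proved that the Perron formula
\begin{equation}\label{E:perron}
u(x,t):=\sup\{v(x,t): v\text{ is a sub-solution of \eqref{E:eq}}\}
\end{equation}
defines the unique solution of \eqref{E:eq}, under the hypothesis that the comparison principle holds, that is, that every sub-solution lies below every super-solution.

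This hypothesis is well understood when $H$ does not depend on $x$ \cite{LS3}, or is linear in the gradient \cite{CFO}; see also Buckdahn, Keller, Ma, and Zhang \cite{BKMZ}, who leave the general nonlinear case open. For nonlinear, $x$-dependent Hamiltonians, the results known to us require special structure. Friz, Gassiat, Lions, and Souganidis \cite{FGLS} and Seeger \cite{SeH} treat a single convex, homogeneous Hamiltonian. Work of Lions and Souganidis, described in \cite[Appendix]{Se} and \cite{So}, treats Hamiltonians modeled on $\frac12|p|^2-f(x)$ or $a(x)(1+|p|^2)^{1/2}$, with either one path or several Brownian ones. Seeger's thesis \cite{SeT} also contains comparison principles with spatial dependence. The restrictions involved are discussed by Gassiat and Seeger \cite[Section 1]{GS}.

The natural question is whether the theorem of \cite{Se} remains true, for smooth Hamiltonians, with the comparison hypothesis simply deleted. The answer depends on the modulus of continuity
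\[
\omega_W(h):=\max_{|t-s|\le h}|W_t-W_s|
\]
through the Osgood-type condition
\begin{equation}\label{E:osgood}
\int_0^T\frac{dh}{\omega_W(h)^2}=\oo .
\end{equation}
The assumptions quoted below are listed in Section \ref{S:assumptions}. They allow any $H\in C^5_b(\RR^d\times\RR^d;\RR^m)$.

\begin{theorem}\label{T:main}
Assume \eqref{A:F}--\eqref{A:W}, and assume that $d=1$ or that \eqref{E:osgood} holds. Let $u_0\in BUC(\RR^d)$.
\begin{enumerate}
\item[(a)] The comparison principle holds for \eqref{E:eq}.
\item[(b)] Formula \eqref{E:perron} defines the unique solution $u$ of \eqref{E:eq}, and $u\in BUC(\RR^d\times[0,T])$.
\item[(c)] Let $W^n$ be paths satisfying the same hypotheses, for instance smooth paths, with $W^n\to W$ uniformly. If $m>1$, assume also that $\mathbb W^n\to\mathbb W$ uniformly and $\sup_n\|\mbf W^n\|_{\mathscr C^\alpha}<\oo$. Then the corresponding solutions converge to $u$ locally uniformly.
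\end{enumerate}
\end{theorem}

By L\'evy's theorem, a Brownian path satisfies $\omega_W(h)=O(\sqrt{h\log(1/h)})$, and hence \eqref{E:osgood}. Theorem \ref{T:main} therefore applies to almost every Stratonovich Brownian rough path, with a null set that does not depend on $F$, $H$, or $u_0$. The next result shows that \eqref{E:osgood} cannot be relaxed.

\begin{theorem}\label{T:counter}
Let $d\ge2$, $m\ge1$, and $F\equiv0$. There exists $H\in C^\oo_b(\RR^d\times\RR^d;\RR^m)$ with the following properties.
\begin{enumerate}
\item[(a)] Let $\omega:(0,T]\to(0,\oo)$ be nondecreasing, with $\int_0^T\omega(h)^{-2}dh<\oo$. Then there exist $u_0\in C^\oo_b(\RR^d)$ and a path $W$ with $\omega_W\le\omega$ for which \eqref{E:eq} has no solution and the comparison principle fails. The path is Lipschitz on $[0,T']$ for every $T'<T$, and it lifts to a geometric $\alpha$-H\"older rough path for every $\alpha\in(\frac13,\frac12)$.
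\item[(b)] If $m=1$ and $W$ is a fractional Brownian motion with Hurst index less than $\frac12$, then, almost surely, the comparison principle fails for some $u_0\in C^\oo_b(\RR^d)$.
\end{enumerate}
\end{theorem}

Thus, for $d\ge2$, Perron's method succeeds for all smooth bounded Hamiltonians and all paths with modulus $\omega$ exactly when $\int_0\omega^{-2}=\oo$. For $\omega(h)=h^\alpha$ this means $\alpha\ge\frac12$, and for $\omega(h)=h^{1/2}\log^\gamma(1/h)$ near $0$ it means $\gamma\le\frac12$. Brownian motion lies on the borderline.

Theorem \ref{T:main} asks for one more derivative of $H$ than \cite{Se}, for global bounds on some derivatives when $m=1$, and for a structure condition on $F$. As in \cite{Se}, $H$ is bounded when $m>1$, so the theorem does not contain the structured, unbounded examples mentioned above. The dichotomy concerns classes of paths with a given modulus; we do not characterize the individual paths for which comparison holds.

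Following Lions and Souganidis, we prove comparison by doubling variables and using local-in-time smooth solutions of the doubled equation as test functions. That the initial datum of this equation should be chosen with care is a theme of \cite{FGLS}. Our datum is a regularization of $R|x-y|$. It stays smooth while $W$ moves by $c/R$, and in that time $R^2$ increases by a bounded amount. The $n$-th step therefore lasts until $W$ has moved by about $n^{-1/2}$, and \eqref{E:osgood} says that these steps exhaust $[0,T]$.

The counterexample uses the fact that an oscillating path and a nonconvex Hamiltonian can raise the convex parts of a solution. Effects of this kind appear, for $x$-independent Hamiltonians, in work of Gassiat \cite{G} and of Lions, Seeger, and Souganidis \cite{LSS}. Here they fill in a well around a point at which the solution is pinned.

\subsection*{Organization of the paper}
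Section \ref{S:assumptions} lists the hypotheses. Section \ref{S:prelim} recalls the notion of solution and collects facts about characteristics. Theorems \ref{T:main} and \ref{T:counter} are proved in Sections \ref{S:comparison} and \ref{S:counter}. The Appendix proves the pathwise Theorem of Sums needed for second-order equations.

\subsection*{Notation}
$S^d$ denotes the symmetric $d\times d$ matrices, $I$ is an identity matrix of the appropriate size, and $J\in S^{2d}$ is the matrix of the quadratic form $(x,y)\mapsto|x-y|^2$. We write $\ip{x}=(1+|x|^2)^{1/2}$ and $B_r(x)$ for an open ball, with $B_r=B_r(0)$. Functions in $C^k_b$ are bounded together with their derivatives up to order $k$. The symbol $D$ never includes time derivatives, and all time intervals are intersected with $[0,T]$. The letter $C$ denotes a constant that may change from line to line.

\section{Assumptions}\label{S:assumptions}

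As in \cite{Se}, the function $F=F(X,p,r,x,t)$ satisfies
\begin{equation}\label{A:F}
\left\{\begin{aligned}
&F\text{ is continuous, bounded for bounded }(X,p,r),\\
&\text{nondecreasing in }X,\text{ and nonincreasing in }r.
\end{aligned}\right.
\end{equation}
We also need a structure condition. For $r$ in any given bounded set, we assume that there is a nondecreasing $\varpi:[0,\oo)\to[0,\oo)$ with $\varpi(0+)=0$ such that
\begin{equation}\label{A:structure}
\left\{\begin{aligned}
&\text{if }\nu,\eta>0\text{ and }-\nu I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\nu J,\text{ then, with }\sigma=|x-y|+|p-q|,\\
&F(X+\eta I,p,r,x,t)-F(Y-\eta I,q,r,y,t)\le\varpi\big(\nu\sigma^2+(1+|p|+|q|)(\sigma+\eta)\big).
\end{aligned}\right.
\end{equation}
This is the usual condition \cite[(3.14)]{CIL}, made stable under perturbations of the gradient and the Hessian. It is a slightly weaker form of the condition used in \cite{GS}. It holds for $F\equiv0$ and for Isaacs operators
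\[
\inf_a\sup_b\left\{\on{tr}\big(\Sigma_{ab}\Sigma_{ab}^t(p,x,t)X\big)+f_{ab}(p,r,x,t)\right\}
\]
in which, uniformly in all parameters, $\Sigma_{ab}$ is bounded and Lipschitz in $(p,x)$ and
\[
|f_{ab}(p,r,x,t)-f_{ab}(q,r,y,t)|\le\varpi\big((1+|p|+|q|)\sigma\big).
\]

The Hamiltonians satisfy
\begin{equation}\label{A:H}
\left\{\begin{aligned}
&\text{if }m=1:\quad H\in C^3,\text{ and }H(0,\cdot),\ D_pH(0,\cdot),\ D_xH,\ D^2H,\ D^3H\text{ are bounded};\\
&\text{if }m>1:\quad H\in C^5_b(\RR^d\times\RR^d;\RR^m).
\end{aligned}\right.
\end{equation}
The hypothesis on the path is that of \cite{Se}:
\begin{equation}\label{A:W}
\left\{\begin{aligned}
&W\in C([0,T];\RR^m),\ W_0=0,\text{ and, if }m>1,\\
&\mbf W=(W,\mathbb W)\in\mathscr C^\alpha_g([0,T];\RR^m)\text{ for some }\alpha\in(\tfrac13,\tfrac12].
\end{aligned}\right.
\end{equation}
Here $\mathscr C^\alpha_g$ is the space of geometric $\alpha$-H\"older rough paths \cite{FH,FV}. Note that \eqref{E:osgood} involves only $W$, and not $\mathbb W$.

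\section{Preliminary remarks and the notion of solution}\label{S:prelim}

\subsection{Characteristics}
The characteristic system is
\[
\begin{gathered}
d\mbf X=-D_pH(\mbf P,\mbf X)\cdot dW,\qquad d\mbf P=D_xH(\mbf P,\mbf X)\cdot dW,\\
dA=(H-\mbf P\cdot D_pH)(\mbf P,\mbf X)\cdot dW.
\end{gathered}
\]
We write its solution at time $t$, started from $(x,p,0)$ at time $s$, as
\[
\mbf X=x+f_{ts}(x,p),\qquad \mbf P=p+g_{ts}(x,p),\qquad A=A_{ts}(x,p).
\]
As differential forms in $(x,p)$,
\begin{equation}\label{E:contact}
dA_{ts}=\mbf P\cdot d\mbf X-p\cdot dx .
\end{equation}
This is classical for smooth paths, and it follows in general by approximation.

\begin{lemma}\label{L:flow}
The maps $f_{ts}$ and $g_{ts}$ are $C^2$. There is a function $\theta(h)=C_0(\omega_W(h)+\sqrt h)$, with $C_0>0$ depending only on $H$, $T$, and, if $m>1$, on $\alpha$ and $\|\mbf W\|_{\mathscr C^\alpha}$, such that
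\begin{equation}\label{E:flow}
|g_{ts}|+|D(f_{ts},g_{ts})|+|D^2(f_{ts},g_{ts})|\le\theta(|t-s|)\quad\text{on }\RR^{2d}.
\end{equation}
Moreover, $|f_{ts}|+|A_{ts}|\le C_R\,\theta(|t-s|)$ for $|p|\le R$. If \eqref{E:osgood} holds, then $\int_0^T\theta(h)^{-2}dh=\oo$.
\end{lemma}

\begin{proof}
If $m=1$, the flow is that of the vector field $V=(-D_pH,D_xH)$ at time $W_t-W_s$. The estimates follow from Gr\"onwall's lemma, since $D_xH$, $DV$, and $D^2V$ are bounded.

If $m>1$, the vector fields belong to $C^4_b$. By \cite[Chapter 11]{FV}, the flow is $C^2$, and its first two derivatives are bounded uniformly in the starting point and solve the differentiated equations. The flow and these derivatives thus solve a rough differential equation whose vector fields are bounded in $C^2$ on the region visited. Their increments are therefore $O(|W_t-W_s|+|t-s|^{2\alpha})$; see \cite[Chapter 8]{FH}. The same holds for $A$ when $p$ is bounded. Since $2\alpha>\frac12$, the estimates follow.

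Finally, \eqref{E:osgood} and monotonicity give $\sum_k2^{-k}\omega_W(2^{-k})^{-2}=\oo$. The integral of $\theta^{-2}$ over $[2^{-k-1},2^{-k}]$ is at least a fixed multiple of $\min\{1,2^{-k}\omega_W(2^{-k})^{-2}\}$, and these numbers also have infinite sum.
\end{proof}

\subsection{Regular solutions}
We call $\Psi$ a \emph{regular solution} of $d\Psi=H(D\Psi,x)\cdot dW$ if $\Psi$, $D\Psi$, and $D^2\Psi$ are continuous and
\[
D\Psi(\mbf X,t)=\mbf P,\qquad\Psi(\mbf X,t)=\Psi(x,s)+A
\]
along each characteristic issued from $(x,D\Psi(x,s))$, for as long as it stays in the domain of $\Psi$. The same term is used for the doubled equation
\begin{equation}\label{E:doubled}
d\Phi=\big(H(D_x\Phi,x)-H(-D_y\Phi,y)\big)\cdot dW .
\end{equation}
For \eqref{E:doubled}, the pairs $(x,p)=(x,D_x\Phi)$ and $(y,q)=(y,-D_y\Phi)$ are both moved by the flow above, and $\Phi$ changes by $A(x,p)-A(y,q)$.

Let $\phi\in C^2(\RR^d)$ have bounded Hessian, and let $\theta(|t-s|)(1+\|D^2\phi\|_\oo)$ be small. Then $x\mapsto\mbf X=x+f_{ts}(x,D\phi(x))$ is a diffeomorphism, and, by \eqref{E:contact},
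\[
S(t,s)\phi(\mbf X):=\phi(x)+A_{ts}(x,D\phi(x))
\]
defines a regular solution. We call $x$ the \emph{foot} of $(\mbf X,t)$. Differentiating the relation $DS(t,s)\phi(\mbf X)=\mbf P$ gives
\begin{equation}\label{E:hessian}
|D^2S(t,s)\phi(\mbf X)-D^2\phi(x)|\le C\theta(|t-s|)(1+\|D^2\phi\|_\oo)^2 .
\end{equation}
If $\phi=\phi_\lambda$ depends smoothly on a parameter, then differentiating the definition and using \eqref{E:contact} gives
\begin{equation}\label{E:param}
\big(\del_\lambda S(t,s)\phi_\lambda\big)(\mbf X)=\del_\lambda\phi_\lambda(x).
\end{equation}
The same computation applies to \eqref{E:doubled}. Near any point $(x_0,t_0)$, a regular solution coincides with $S(t,t_0)\phi$ for some $\phi\in C^2_b(\RR^d)$.

\begin{lemma}\label{L:min}
Let $\Psi_1,\Psi_2$ be regular solutions, of the single or the doubled equation, near $K\times[t_1,t_2]$, with $K$ compact. If, for each $t$, the minimum $\mu(t)$ of $(\Psi_2-\Psi_1)(\cdot,t)$ over $K$ is attained at an interior point, then $\mu$ is constant.
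\end{lemma}

\begin{proof}
At an interior minimum point the gradients agree, so $\Psi_2-\Psi_1$ is constant along a common characteristic. Hence every $t$ is a local maximum point of the continuous function $\mu$. The set on which $\mu$ attains its minimum is then open and closed.
\end{proof}

\subsection{Sub- and super-solutions}
The following is the definition used in \cite{Se}.

\begin{definition}\label{D:sol}
An upper-semicontinuous function $u$ on $\RR^d\times[0,T]$, bounded above and with $u(\cdot,0)\le u_0$, is a sub-solution of \eqref{E:eq} if
\[
\psi'(t_0)\le F(D^2\phi(x_0),D\phi(x_0),u(x_0,t_0),x_0,t_0)
\]
whenever $\phi\in C^2_b(\RR^d)$, $\psi\in C^1([0,T])$, and $u(x,t)-S(t,t_0)\phi(x)-\psi(t)$ has a local maximum at $(x_0,t_0)\in\RR^d\times(0,T]$. Super-solutions are defined symmetrically. A solution is a function that is both.
\end{definition}

In particular, solutions are bounded and continuous. If $v$ is a super-solution, then $-v$ is a sub-solution for the data $-H(-p,x)$ and $-F(-X,-p,-r,x,t)$, so statements about sub-solutions have counterparts for super-solutions. We use Seeger's theorem in the following form.

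\begin{theorem}[{\cite[Theorem 1.1 and Section 4]{Se}}]\label{T:seeger}
Assume \eqref{A:F} and \eqref{A:W}. Let $H\in C^2_b(B_R\times\RR^d)$ for all $R$ if $m=1$, and $H\in C^4_b$ if $m>1$. If the comparison principle holds for \eqref{E:eq}, then \eqref{E:perron} defines a solution.
\end{theorem}

Only the past matters in Definition \ref{D:sol}, as the next lemma shows. In particular, sub-solutions may be restricted to closed subintervals of $[0,T]$.

\begin{lemma}\label{L:onesided}
Let $u$ be a sub-solution, $\Psi$ a regular solution near $(x_0,t_0)$, $t_0>0$, and $\psi\in C^1$. If $u-\Psi-\psi$ has a local maximum at $(x_0,t_0)$ relative to $\{t\le t_0\}$, then $\psi'(t_0)\le F(D^2\Psi,D\Psi,u,x_0,t_0)$ at $(x_0,t_0)$.
\end{lemma}

\begin{proof}
Replace $\Psi$ by the regular solution that equals $\Psi(\cdot,t_0)+|x-x_0|^4$ at time $t_0$. By Lemma \ref{L:min}, it is locally at least $\Psi$. After adding $(t-t_0)^2$ to $\psi$, we may therefore assume that the maximum is strict. Then $u-\Psi-\psi-n(t-t_0)_+^2$ has local maxima at points $(x_n,t_n)\to(x_0,t_0)$, with $u(x_n,t_n)\to u(x_0,t_0)$. Apply Definition \ref{D:sol} there, discard the nonnegative term $2n(t_n-t_0)_+$, and let $n\to\oo$.
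\end{proof}

\section{The comparison principle and the Perron solution}\label{S:comparison}

Theorem \ref{T:main} is obtained by iterating the following short-time estimate.

\begin{lemma}\label{L:step}
Assume \eqref{A:F}--\eqref{A:W}. There are constants $c_*,C_*>0$, depending only on $d$, with the following property. Let $u$ and $v$ be a sub- and a super-solution, with possibly different initial data, and set $D_0=(\sup u-\inf v)_+$. For each $\gamma>0$ there is $K\ge1$, depending only on $\gamma$, $F$, $\sup u$, and $\inf v$, such that the following holds. Let $M\ge0$, $R\ge1+2D_0$, and $h\in(0,T]$ satisfy $Kh\le\log2$ and
\[
R\,\theta(h)\le c_*\quad\text{if }d\ge2,\qquad\theta(h)\le c_*\quad\text{if }d=1.
\]
If $u(x,s)-v(y,s)\le M+R|x-y|$ for all $x,y$, then, for all $x,y$ and $t\in[s,s+h]$,
\[
u(x,t)-v(y,t)\le M+\gamma(t-s)+\big(e^{Kh}R+C_*\theta(h)\big)|x-y|.
\]
\end{lemma}

Its proof has two ingredients. The first is a test function. For $\eps\in(0,1)$ and $\kappa\in(0,1]$, put $w(z)=(\eps^2+|z|^2)^{1/2}$, and let $\varphi$ be a smooth function with
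\begin{equation}\label{E:phi}
|D\varphi|\le1,\qquad0\le D^2\varphi\le\frac{\kappa}{w}\,I,\qquad\eps':=\sup|\varphi-w|<\oo.
\end{equation}

\begin{lemma}\label{L:test}
There are $c_0,C>0$, depending only on $d$, with the following property. Let $R\ge1$, $\Lambda\ge1+\kappa R$, $\delta=\theta(h)\le c_0/\Lambda$, and $0<\beta\le\delta\eps$. Then \eqref{E:doubled} has a regular solution $\Phi=\Phi(x,y,t;R)$ on $\RR^{2d}\times[s,s+h]$ with
\[
\Phi(x,y,s;R)=R\varphi(x-y)+\beta\ip y.
\]
With $w=w(x-y)$, it satisfies:
\begin{enumerate}
\item[(a)] $|\Phi-R\varphi(x-y)-\beta\ip y|\le C\delta w+C_R\beta$, where $C_R$ is independent of $\beta$ and $\eps$;
\item[(b)] $|D_x\Phi|+|D_y\Phi|\le CR$ and $|D_x\Phi+D_y\Phi|\le C\delta w$;
\item[(c)] $D^2\Phi<C(\Lambda/w)J+C(w/\Lambda)I$ wherever $w\le1$;
\item[(d)] $\del_R\Phi$ exists, is jointly continuous, and satisfies $\del_R\Phi\ge w/2-\eps'$.
\end{enumerate}
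\end{lemma}

The second ingredient is a Theorem of Sums. Such a result is due to Lions and Souganidis \cite{LS3} when $H$ is independent of $x$, and a version with $x$-dependence is stated in \cite[Appendix]{Se}. We prove the form we need in the Appendix.

\begin{lemma}\label{L:sums}
Let $u$ and $v$ be a sub- and a super-solution, $\hat t\in(0,T]$, and $b\in\RR$. Let $\Phi$ be a regular solution of \eqref{E:doubled} near $(\hat x,\hat y,\hat t)$, defined at least for $t\le\hat t$. Suppose that
\[
u(x,t)-v(y,t)-\Phi(x,y,t)-bt
\]
has a local maximum at $(\hat x,\hat y,\hat t)$ relative to $\{t\le\hat t\}$, and that $D^2\Phi<\nu J+\eta I$ there, with $\nu,\eta>0$. Let $p=D_x\Phi$ and $q=-D_y\Phi$ at that point. Then there are $X,Y\in S^d$ such that
\[
-6\nu I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le6\nu J
\]
and
\[
b\le F(X+\eta I,p,u(\hat x,\hat t),\hat x,\hat t)-F(Y-\eta I,q,v(\hat y,\hat t),\hat y,\hat t).
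\]
\end{lemma}

We first deduce the theorem, which shows where \eqref{E:osgood} enters.

\begin{proof}[Proof of Theorem \ref{T:main}]
(a) Let $u$ and $v$ be a sub- and a super-solution of \eqref{E:eq}. Fix $\gamma>0$, and let $K$ be as in Lemma \ref{L:step}. Since $u_0\in BUC(\RR^d)$, for all large $R_0$,
\[
u(x,0)-v(y,0)\le u_0(x)-u_0(y)\le\gamma+R_0|x-y|.
\]
We apply Lemma \ref{L:step} on consecutive intervals of lengths $h_0,h_1,\ldots$, with
\[
R_{n+1}=e^{Kh_n}R_n+C_*\theta(h_n),
\]
and claim that finitely many steps cover $[0,T]$.

If $d=1$, we take all $h_n$ equal, and the claim is clear. If $d\ge2$, define $h_n$ by $\theta(h_n)=c_*/R_n$. This is possible, with $Kh_n\le\log2$, if $R_0$ is large, because $\theta$ is continuous and strictly increasing and $R_n\ge R_0$. Then $R_{n+1}^2\le e^{2Kh_n}(R_n^2+C)$. Suppose that $\sum_nh_n\le T$. It follows that $R_n^2\le e^{2KT}(R_0^2+Cn)$, so that $\theta(h_n)\ge c(n+1)^{-1/2}$ for some $c>0$. Therefore
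\[
\sum_{n\ge0}h_n\ge\sum_{n\ge0}\Big|\Big\{h\in(0,T]:\theta(h)\le\frac{c}{\sqrt{n+1}}\Big\}\Big|=\int_0^T\Big\lfloor\frac{c^2}{\theta(h)^2}\Big\rfloor\,dh=\oo
\]
by Lemma \ref{L:flow}. This contradiction proves the claim.

Consequently, for some finite $R_\gamma$,
\begin{equation}\label{E:modulus}
u(x,t)-v(y,t)\le\gamma(1+T)+R_\gamma|x-y|\quad\text{for all }x,y\in\RR^d,\ t\in[0,T].
\end{equation}
Taking $x=y$ and $\gamma\to0$ gives $u\le v$.

\smallskip
(b) Uniqueness follows from (a), and Theorem \ref{T:seeger} shows that \eqref{E:perron} is a solution. By \eqref{E:modulus} with $v=u$, it is uniformly continuous in $x$, uniformly in $t$.

For continuity in time, let $\phi\in C^2_b(\RR^d)$ and $M\ge0$. There are $h_\phi,C_\phi>0$, depending only on $\|\phi\|_{C^2_b}$, $F$, $H$, and $\theta$, such that
\[
S(t,s)\phi+M+C_\phi(t-s)
\]
is a super-solution on $[s,s+h_\phi]$. Indeed, suppose that a test function $S(t,t_0)\tilde\phi+\psi$ touches it from below at $(x_0,t_0)$. The gradients agree there, and following the common characteristic backward gives $\psi'(t_0)\ge C_\phi$. By \eqref{A:F} and \eqref{E:hessian}, this dominates the value of $F$ if $C_\phi$ is large. Likewise $S(t,s)\phi-M-C_\phi(t-s)$ is a sub-solution. Applying (a) on $[s,s+h_\phi]$, using Lemma \ref{L:flow}, and enlarging $C_\phi$, we obtain
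\begin{equation}\label{E:time}
\|u(\cdot,t)-\phi\|_\oo\le\|u(\cdot,s)-\phi\|_\oo+C_\phi\,\theta(t-s)\quad\text{for }0\le t-s\le h_\phi.
\end{equation}
Choosing for $\phi$ a mollification of $u(\cdot,s)$ shows that $u\in BUC(\RR^d\times[0,T])$.

\smallskip
(c) We use the half-relaxed limits of Barles and Perthame \cite{BP}. The functions $\theta$ associated with the $W^n$ are dominated by a common modulus, so \eqref{E:time} holds for the solutions $u^n$ uniformly in $n$. Iterating it with $\phi=0$ shows that the $u^n$ are uniformly bounded. Using it with $s=0$ shows that their upper and lower half-relaxed limits $\oline u$ and $\underline u$ equal $u_0$ at $t=0$.

The flows driven by $W^n$ converge locally uniformly together with their first derivatives; for $m>1$, this is the continuity of rough flows \cite[Chapter 11]{FV}, applied with an exponent in $(\frac13,\alpha)$. Hence $S^n(t,t_0)\phi\to S(t,t_0)\phi$ locally uniformly with two space derivatives, for $t$ near $t_0$.

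A local maximum of $\oline u-S(t,t_0)\phi-\psi$ can be made strict as in the proof of Lemma \ref{L:onesided}. Along a subsequence, it is then a limit of local maxima of $u^n-S^n(t,t_0)\phi-\psi$, with convergence of the values. Passing to the limit in the corresponding inequalities shows that $\oline u$ is a sub-solution. Similarly, $\underline u$ is a super-solution. By (a), $\oline u\le u\le\underline u$, which proves (c).
\end{proof}

For smooth paths the test functions are $C^1$ in time, so classical viscosity solutions are pathwise solutions. Part (c) therefore identifies \eqref{E:perron} with the limit of classical solutions driven by smooth approximations of $\mbf W$.

\begin{proof}[Proof of Lemma \ref{L:test}]
Fix $t\in[s,s+h]$, and write $f,g,A$ for $f_{ts},g_{ts},A_{ts}$. In this proof, $(x,y)$ is the starting point of a characteristic, $z=x-y$, and $w=w(z)$. The initial momenta are
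\[
p=RD\varphi(z),\qquad q=p-\beta D\ip y.
\]
Let $(\mbf X,\mbf P)$ and $(\mbf Y,\mbf Q)$ be the images of $(x,p)$ and $(y,q)$ under the flow, and let $\mbf Z=\mbf X-\mbf Y$. For $k\in\{f,g\}$, set $\Delta k=k(x,p)-k(y,q)$. Then
\[
\mbf Y=y+f(y,q),\qquad\mbf Z=z+\Delta f,\qquad\mbf P-\mbf Q=\beta D\ip y+\Delta g.
\]
By \eqref{E:flow}, $|\Delta k|\le\delta(|z|+\beta)\le2\delta w$. In particular, if $c_0$ is small, then $\frac12w\le w(z')\le2w$ for all $z'$ on the segment from $z$ to $\mbf Z$. It therefore does not matter whether the estimates are proved with $w(z)$ or with $w(\mbf Z)$.

\emph{Invertibility.} Measure a tangent vector $(dy,dz)$ by
\[
n=|dy|+\frac\Lambda w|dz|.
\]
By \eqref{E:phi}, $|dp|\le n$, $|dq|\le n$, and $|dp-dq|\le\beta|dy|$. From
\[
d\Delta k=\big(Dk(x,p)-Dk(y,q)\big)(dy,dq)+Dk(x,p)(dz,dp-dq)
\]
and \eqref{E:flow}, we get $|d\Delta k|\le C\delta wn$. Also $|d(k(y,q))|\le C\delta n$. Hence, if $c_0$ is small,
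\[
|d\mbf Y-dy|+\frac\Lambda w|d\mbf Z-dz|\le C\delta\Lambda n\le\frac n2 ,
\]
and so
\begin{equation}\label{E:inverse}
n\le2N,\qquad\text{where}\quad N:=|d\mbf Y|+\frac\Lambda w|d\mbf Z|.
\end{equation}
Thus $(y,z)\mapsto(\mbf Y,\mbf Z)$ is a local diffeomorphism. It is proper, because $|\mbf Z-z|\le2\delta w$ and $|\mbf Y-y|\le C_R$. It is therefore a diffeomorphism of $\RR^{2d}$. Define
\[
\Phi(\mbf X,\mbf Y,t;R)=R\varphi(z)+\beta\ip y+A(x,p)-A(y,q).
\]
By \eqref{E:contact}, $d\Phi=\mbf P\cdot d\mbf X-\mbf Q\cdot d\mbf Y$. Hence $\Phi$ is $C^2$ in space, and, by the flow property, it is a regular solution.

\emph{The estimates.} Part (b) follows from $|g|\le\delta$ and $|\mbf P-\mbf Q|\le\beta+2\delta w\le3\delta w$. Part (d) follows from \eqref{E:param}, which gives $\del_R\Phi(\mbf X,\mbf Y,t;R)=\varphi(z)$.

For (a), write \eqref{E:contact} at a point $(x',p')$ as $dA=g\cdot dx'+(p'+g)\cdot df$. Integrate along the segment from $(y,q)$ to $(x,p)$, on which $|p'-p|\le\beta$. This gives
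\[
|A(x,p)-A(y,q)-p\cdot(\mbf Z-z)|\le\delta|z|+2(\beta+\delta)\delta w\le C\delta w.
\]
On the other hand, by \eqref{E:phi},
\[
0\le R\varphi(\mbf Z)-R\varphi(z)-p\cdot(\mbf Z-z)\le C\frac{\Lambda}{w}|\mbf Z-z|^2\le C\Lambda\delta^2w\le C\delta w.
\]
Together with $|\ip{\mbf Y}-\ip y|\le C_R$, this proves (a).

For (c), the bounds above and \eqref{E:inverse} give $|d(\mbf P-\mbf Q)|\le C\delta wN$ and $|d\mbf Q|\le CN$. Also $|d\mbf Z|\le wN/\Lambda$, and $|d\mbf X|\le CN$ when $w\le2$. The quadratic form $D^2\Phi$, evaluated at $(d\mbf X,d\mbf Y)$, is therefore
\[
d(\mbf P-\mbf Q)\cdot d\mbf X+d\mbf Q\cdot d\mbf Z\le C\frac w\Lambda N^2\le C\frac w\Lambda|d\mbf Y|^2+C\frac\Lambda w|d\mbf Z|^2 .
\]
Increasing $C$ makes the matrix inequality strict.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:step}]
If $d\ge2$, take $\kappa=1$ and $\varphi=w$. If $d=1$, take $\kappa=1/(2R)$ and define $\varphi$ by
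\[
\varphi(0)=0,\qquad\varphi'(z)=\chi\big(\kappa\on{arsinh}(z/\eps)\big),
\]
where $\chi$ is smooth and odd, $0\le\chi'\le1$, and $\chi=1$ on $[2,\oo)$. In both cases \eqref{E:phi} holds, and $\eps'\to0$ as $\eps\to0$. Put $\Lambda=1+2\kappa R$ and $\delta=\theta(h)$. Then $\Lambda\le3R$, and $\Lambda=2$ if $d=1$. If $c_*$ is small, Lemma \ref{L:test} applies with any parameter in $[R,2R]$, and the factor $C\delta$ in its part (a) is at most $\frac12$.

Let $R(t)=Re^{K(t-s)}\in[R,2R]$, where $K$ is chosen below, and let $\gamma'=2R\eps'+C_{2R}\beta$. On $\RR^{2d}\times[s,s+h]$, consider
\[
E(x,y,t)=u(x,t)-v(y,t)-\Phi(x,y,t;R(t))-M-\gamma(t-s)-\gamma'.
\]
We show that $E\le0$ if $\eps$ is small and $0<\beta\le\delta\eps$. In view of Lemma \ref{L:test}(a), the result then follows on letting $\beta\to0$ and $\eps\to0$.

The hypothesis gives $E(\cdot,\cdot,s)\le0$, and Lemma \ref{L:test}(a) gives
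\[
E\le u(x,t)-v(y,t)-\tfrac12Rw(x-y)-\beta\ip y.
\]
If $\sup E>0$, then the supremum is attained at a point $(\hat x,\hat y,\hat t)$ with $\hat t>s$. With $w=w(\hat x-\hat y)$, we have there
\[
u(\hat x,\hat t)>v(\hat y,\hat t),\qquad Rw\le2D_0,\qquad w\le1.
\]
Set $\hat R=R(\hat t)$ and
\[
b=K\hat R\,\del_R\Phi(\hat x,\hat y,\hat t;\hat R)+\tfrac34\gamma.
\]
By the continuity of $\del_R\Phi$, for $(x,y,t)$ near $(\hat x,\hat y,\hat t)$ with $t\le\hat t$,
\[
\Phi(x,y,t;R(t))+\gamma(t-\hat t)\le\Phi(x,y,t;\hat R)+b(t-\hat t).
\]
Lemma \ref{L:sums} therefore applies to $\Phi(\cdot\,;\hat R)$, with $\nu=C\Lambda/w$ and $\eta=Cw/\Lambda$. By Lemma \ref{L:test}(b), $|p|+|q|\le CR$ and $|\hat x-\hat y|+|p-q|\le Cw$. The monotonicity of $F$ in $r$, together with \eqref{A:structure} for $r\in[\inf v,\sup u]$, yields
\[
b\le\varpi(C_1Rw),
\]
where $C_1$ depends only on $d$. Now choose $K\ge1$ so that $\varpi(C_1\sigma)\le\frac12\gamma+\frac12K\sigma$ for $0<\sigma\le2D_0$. Using Lemma \ref{L:test}(d), we find
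\[
\tfrac12KRw-2KR\eps'+\tfrac34\gamma\le b\le\tfrac12\gamma+\tfrac12KRw,
\]
which is false for small $\eps$.
\end{proof}

\section{The counterexample}\label{S:counter}

Until the last paragraph of the proof of Theorem \ref{T:counter}, we take $d=2$, $m=1$, and $F\equiv0$.

\subsection{The Hamiltonian}
For integers $j\ge23$ and odd $n$ with $0<n<2^{j-20}$, let $e=e_{j,n}$ be the unit vector with argument $2\pi n2^{20-j}$. We say that $e$ has generation $j$. Its sign is $\varsigma_e=1$ if $n\equiv1$ and $\varsigma_e=-1$ if $n\equiv3\pmod4$. Define a tube and its core by
\begin{align*}
\mathcal T_e&=\{p:2^{j-5}\le p\cdot e\le2^{j+5},\ |p\cdot e^\perp|\le1\},\\
\mathcal C_e&=\{p:2^{j-4}<p\cdot e<2^{j+4},\ |p\cdot e^\perp|<\tfrac12\}.
\end{align*}

The tubes are disjoint. Indeed, a point of $\mathcal T_e$ has norm between $2^{j-5}$ and $2^{j+6}$, and makes an angle at most $2^{5-j}$ with $e$. If two tubes of generations $j\le j'$ meet, then $j'\le j+11$ and their directions differ by at most $2^{6-j}$. But distinct directions of these generations differ by at least $2\pi2^{20-j'}>2^{6-j}$. Similarly, the coordinate axes correspond to even $n$, so every tube is at distance greater than $1$ from them.

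Let $\chi_e$ be a product of two fixed cut-off functions, of $2^{-j}p\cdot e$ and of $p\cdot e^\perp$, which is supported in $\mathcal T_e$ and equals $1$ on $\mathcal C_e$. Let $\zeta\in C^\oo_c(\RR^2)$ equal $1$ on $B_1$, and set
\begin{equation}\label{E:H}
H(p,x)=\zeta(x)\sum_e\varsigma_e\,\chi_e(p)\,e\cdot x .
\end{equation}
Then $H\in C^\oo_b$, and:
\begin{enumerate}
\item[(H1)] $H(p,0)=0$ for all $p$;
\item[(H2)] $H(p,x)=0$ if $p$ is within distance $1$ of a coordinate axis;
\item[(H3)] $H(p,x)=\varsigma_e\,e\cdot x$ for $p\in\mathcal C_e$ and $x\in B_1$;
\item[(H4)] given $j\ge23$ and a sign, every unit vector is within angle $2^{24-j}$ of some $e$ of that generation and sign.
\end{enumerate}

\subsection{The two main steps}
The first step says that the noise cannot raise the solution at the origin.

\begin{lemma}\label{L:pin}
If $0\le u_0\le1$ and $u_0(0)=0$, then, for every continuous path, $0$ is a sub-solution of \eqref{E:eq} and $\oline v(x,t)=\mbf 1_{\{x\ne0\}}$ is a super-solution.
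\end{lemma}

\begin{proof}
The function $\oline v$ is lower-semicontinuous. Suppose that $\oline v-S(t,t_0)\phi-\psi$ has a local minimum at $(x_0,t_0)$. Either $x_0=0$, or $D\phi(x_0)=0$. By (H1) or (H2), the characteristic from $(x_0,D\phi(x_0))$ has $\mbf X\equiv x_0$ and $A\equiv0$. Hence $S(t,t_0)\phi(x_0)=\phi(x_0)$ for $t$ near $t_0$, and so $\psi'(t_0)\ge0$. The argument for $0$ is the same.
\end{proof}

The second step says that a sufficiently rough path raises the solution everywhere else. Put $a_k=100^{-k}$, and let $(h_k)_{k\ge1}$ be positive numbers with
\begin{equation}\label{E:summable}
\sum_kh_k/a_k^2<\oo.
\end{equation}
We say that $W$ \emph{oscillates at level $k$ at time $t$} if $t\ge h_k$ and $|W_t-W_s|\ge a_k$ for some $s\in[t-h_k,t]$. This is akin to the H\"older roughness of Hairer and Pillai \cite{HP}.

\begin{lemma}\label{L:fill}
Let $\ell>0$ and $\eps\in(0,1)$. For every sufficiently large $k_0$ there is $\rho_*>0$, and for every $\rho'>0$ there is then an integer $k_1$, all independent of $W$, such that the following holds. Let $[t_0,t_1]\subset[0,T]$ have length $2\ell$, and suppose that $W$ oscillates at every level $k\in(k_0,k_1]$ at every time in $[t_1-\ell,t_1]$. Let $v\ge0$ be a super-solution, $L\in(0,1]$, and $0<\rho\le\rho_*$. Then
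\[
v(x,t_0)\ge L\ \text{ for }|x|\ge\rho\qquad\text{implies}\qquad v(x,t_1)\ge L-\eps\ \text{ for }|x|\ge\rho'.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:counter}]
(a) \emph{The scales.} Let $m_k$ be the length of the interval $\{h\in(0,T]:\omega(h)<500a_k\}$. Summing a geometric series under the integral sign gives
\[
\sum_{k\ge1}\frac{m_k}{a_k^2}\le2\cdot500^2\int_0^T\frac{dh}{\omega(h)^2}<\oo.
\]
Define
\[
g_k=a_k^2\sum_{i\ge1}2^{-|k-i|}\Big(\frac{m_i}{a_i^2}+\frac1{i^2}\Big),\qquad h_k=2g_k.
\]
Then \eqref{E:summable} holds, and
\begin{equation}\label{E:scales}
g_k\ge\max\Big\{m_k,\frac{a_k^2}{k^2}\Big\},\qquad\frac{a_k}{g_k}\le\frac1{50}\cdot\frac{a_{k+1}}{g_{k+1}} .
\end{equation}

\emph{The path.} For $j\ge0$, put $s_j=T(1-2^{-j})$, $\ell_j=(s_{j+1}-s_j)/2$, and $\eps_j=2^{-j-2}$. Apply Lemma \ref{L:fill} to $(\ell_j,\eps_j)$ to obtain $k_0(j)$ and $\rho_*(j)$, with $k_0(j)$ so large that $h_k\le\ell_j$ for $k>k_0(j)$. Choose $0<\rho_j\le\rho_*(j)$ with $\rho_j\to0$, and let $k_1(j)$ correspond to $\rho'=\rho_{j+1}$. We may take $k_1(j)$ strictly increasing. Let $\tau_k=s_j$ for the least $j$ such that $k\le k_1(j)$, so that $\tau_k\to T$. Set
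\[
W_t=\sum_{k\ge1}4a_k\on{dist}\Big(\frac{(t-\tau_k)_+}{g_k},\,2\ZZ\Big).
\]
The $k$-th term takes values in $[0,4a_k]$ and has Lipschitz constant $4a_k/g_k$. Only finitely many terms are nonzero on $[0,T']$ if $T'<T$, so $W$ is Lipschitz there.

If $h\le T$ and $g_{k+1}<h\le g_k$, then, by \eqref{E:scales},
\[
\omega_W(h)\le\sum_{i\le k}4a_i\frac{g_k}{g_i}+\sum_{i>k}4a_i\le5a_k=500a_{k+1}\le\omega(h),
\]
the last inequality because $h>m_{k+1}$. If $g_1<h\le T$, then $\omega_W(h)\le5a_1\le\omega(h)$. The same bounds, with $g_{k+1}\ge a_{k+1}^2/(k+1)^2$, show that $W$ is $\alpha$-H\"older for every $\alpha<\frac12$.

If $t-h_k\ge\tau_k$, the $k$-th term runs through a full period on $[t-h_k,t]$. At some time in this interval it thus differs by at least $2a_k$ from its value at $t$. The remaining terms change by at most
\[
\sum_{i<k}8a_i\frac{g_k}{g_i}+\sum_{i>k}4a_i\le\Big(\frac8{49}+\frac4{99}\Big)a_k<a_k.
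\]
Hence $W$ oscillates at every level $k\in(k_0(j),k_1(j)]$ at every time in $[s_{j+1}-\ell_j,s_{j+1}]$.

\emph{Nonexistence.} Let $u_0$ be smooth, with $0\le u_0\le1$, $u_0(0)=0$, and $u_0=1$ for $|x|\ge\rho_0$. Suppose that $u$ is a solution. Theorem \ref{T:main}(a) applies on $[0,T']$ for every $T'<T$, so Lemma \ref{L:pin} gives $0\le u\le\oline v$ for $t<T$. By continuity, $u\ge0$ everywhere and $u(0,T)=0$. On the other hand, Lemma \ref{L:fill} and induction give
\[
u(x,s_j)\ge1-\sum_{i<j}\eps_i\ge\frac12\quad\text{for }|x|\ge\rho_j.
\]
Letting $j\to\oo$, we find $u(x,T)\ge\frac12$ for all $x\ne0$, which contradicts the continuity of $u$. So there is no solution, and, by Theorem \ref{T:seeger}, the comparison principle fails.

\smallskip
(b) Let $\mathfrak h<\frac12$ be the Hurst index. Choose $\gamma\in(\mathfrak h,\frac12)$ and put $h_k=a_k^{1/\gamma}$, so that \eqref{E:summable} holds. The small ball estimate of Monrad and Rootz\'en \cite{MR} states, after scaling, that
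\[
\mathbb P\Big(\max_{[0,h]}|W|\le a\Big)\le\exp\big(-cha^{-1/\mathfrak h}\big)\quad\text{for }0<a<h^{\mathfrak h}.
\]
If $W$ fails to oscillate at level $k$ at some $t\in[h_k,T]$, then its increments are at most $2a_k$ on one of the intervals $[ih_k/2,(i+1)h_k/2]\subset[0,T]$. For large $k$, this has probability at most $2Th_k^{-1}\exp(-c'a_k^{1/\gamma-1/\mathfrak h})$, which is summable. Thus, almost surely, $W$ oscillates at all sufficiently large levels at all times in $[T/2,T]$.

Fix such a path. Apply Lemma \ref{L:fill} with $\ell=T/2$, $\eps=\frac12$, and $k_0$ large, and take $u_0$ as in (a) with $\rho_0=\rho_*$. If the comparison principle held, Theorem \ref{T:seeger} would give a solution $u$, with $0\le u\le\oline v$ by Lemma \ref{L:pin}. Since $\rho'$ is arbitrary, Lemma \ref{L:fill} would give $u(x,T)\ge\frac12$ for $x\ne0$, while $u(0,T)=0$. This contradicts continuity.

\smallskip
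It remains to treat general $d$ and $m$. If $m>1$, use $(H,0,\ldots,0)$ and the path $(W,0,\ldots,0)$, lifted by $\mathbb W^{11}_{st}=\frac12(W_t-W_s)^2$ with all other entries zero. The characteristics are unchanged. If $d>2$, let $H$, $u_0$, and $\oline v$ be independent of the extra variables. Lemma \ref{L:pin} remains valid with the same proof. Comparison, which holds for $t<T$ in (a) and is assumed for contradiction in (b), forces a solution to be invariant under translations in the extra variables. It is then a solution of the planar problem, and the arguments above apply.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:fill}]
We use the following minimum principle. Let $N$ be a bounded open set, and let $\Psi$ be a regular solution near $\oline N\times[s,s']$. If $\Psi\le v$ on $\oline N\times\{s\}$ and on $\del N\times[s,s']$, then $\Psi\le v$ on $\oline N\times[s,s']$. Indeed, otherwise $v-\Psi+\delta(t-s)$ has, for small $\delta>0$, a negative minimum in $N\times(s,s']$, and Lemma \ref{L:onesided} for super-solutions gives $-\delta\ge0$.

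\emph{Step 1: the outer region.} Let $\psi_0$ be smooth and nondecreasing, equal to $0$ on $(-\oo,\rho]$ and to $L$ on $[\sqrt2\rho,\oo)$. By (H2), the functions $\psi_0(\pm x_i)-\beta\ip x$, for $i=1,2$ and $0<\beta<1$, are stationary regular solutions. They lie below $v$ at time $t_0$, and they are negative for large $|x|$. Applying the minimum principle on large balls and letting $\beta\to0$, we get
\begin{equation}\label{E:outer}
v(x,t)\ge L\quad\text{for }|x|\ge2\rho,\ t\in[t_0,t_1].
\end{equation}

\emph{Step 2: the barrier.} Set
\[
B=2^{54},\qquad r_k=\frac{4h_k}{\ell a_k},\qquad\delta_k=\frac{4Br_{k-1}}{a_k}.
\]
By \eqref{E:summable}, $r_k\to0$ and $\sum\delta_k<\oo$. Let $k_0$ be so large that $\sum_{k>k_0}\delta_k\le\eps/2$ and $h_k\le\ell$ for $k>k_0$. Put $\rho_*=\min\{\frac15,\frac12r_{k_0}\}$ and $\rho''=\eps\rho'/4$, and let $k_1$ be the least $k>k_0$ with $r_k\le\rho''$. For $r\ge0$, define
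\[
U(r)=-\frac{2\rho''}{r+\rho''}-\sum_{k>k_0}\delta_k\frac{r_{k-1}}{r+r_{k-1}} .
\]
This function is continuous, negative, increasing, concave, and smooth for $r>0$, and $r^2U'(r)$ is increasing. Moreover, $U\le-1$ on $[0,\rho'']$ and $U\ge-\eps$ on $[\rho',\oo)$. In view of \eqref{E:outer}, it suffices to prove that
\[
v(x,t)\ge b(x,t):=L+\frac{t-t_1}{\ell}+U(|x|)\quad\text{on }\oline B_{4\rho}\times[t_0,t_1].
\]

Suppose instead that the minimum of $v-b$ over this set is $-\mu<0$, attained at $(\hat x,\hat t)$, and let $r=|\hat x|$. Since $v\ge0$, we have $\hat t>t_1-\ell$ and $r>\rho''$. By \eqref{E:outer}, $r<2\rho\le r_{k_0}$. Let $k$ be the least integer greater than $k_0$ with $r_k\le r$. Then $k\le k_1$ and $r<r_{k-1}$, so that
\begin{equation}\label{E:lambda}
\lambda:=U'(r)\ge\frac{\delta_k}{4r_{k-1}}=\frac B{a_k},\qquad\frac{h_k}\ell\le\frac{a_kr}4.
\end{equation}
Also, $\lambda/4\le U'\le4\lambda$ on $[r/2,2r]$.

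\emph{Step 3: a plane wave that rises faster than the barrier.} Let $s$ be the last time before $\hat t$ at which $|W_{\hat t}-W_s|=a_k$. Then $t_0\le\hat t-h_k\le s$, and $|W_t-W_s|\le2a_k$ on $[s,\hat t]$. Let $\varsigma$ be the sign of $W_{\hat t}-W_s$, and choose $j$ with $2^j\le\lambda<2^{j+1}$. By (H4), there is a direction $e$ of generation $j$ and sign $\varsigma$ whose angle with $\hat x$ is at most $2^{25}/\lambda$. Define
\[
\psi(z)=U(z)-\frac{\lambda(z-r)^2}{16r},\qquad N=\{x:|x|<2r,\ e\cdot x>r/2\},
\]
and
\[
\Psi(x,t)=L-\mu+\frac{s-t_1}\ell+\psi(e\cdot x)+\varsigma(W_t-W_s)\,e\cdot x .
\]
Note that $\hat x\in N$ and $\oline N\subset B_{4\rho}\subset B_1$. On $[r/2,2r]$ we have $\lambda/8\le\psi'\le5\lambda$. Hence $D\Psi=(\psi'+\varsigma(W_t-W_s))e$ lies in $\mathcal C_e$ on $\oline N\times[s,\hat t]$. By (H3), the characteristics there have constant $\mbf X$, and $\Psi$ is a regular solution.

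We claim that $\Psi\le b-\mu$ on the parabolic boundary of $N\times[s,\hat t]$. At $t=s$, this follows from $\psi(e\cdot x)\le U(|x|)$. Let $x\in\del N$ and $z=e\cdot x$. If $|z-r|\ge r/2$, then $\psi(z)\le U(|x|)-\lambda r/64$. Otherwise $|x|=2r$ and $z<3r/2$, so that $\psi(z)\le U(|x|)-\lambda r/8$. Since $|(W_t-W_s)z|\le4a_kr\le\lambda r/64$ and $b$ increases in $t$, the claim follows.

As $b-\mu\le v$, the minimum principle gives
\[
\Psi(\hat x,\hat t)\le v(\hat x,\hat t)=b(\hat x,\hat t)-\mu.
\]
However, $0\le r-e\cdot\hat x\le\frac12r(2^{25}/\lambda)^2\le r/4$ and $\psi(r)=U(r)$. Therefore, by \eqref{E:lambda},
\begin{align*}
\Psi(\hat x,\hat t)-b(\hat x,\hat t)+\mu&=a_k\,e\cdot\hat x-\frac{\hat t-s}\ell-\big(\psi(r)-\psi(e\cdot\hat x)\big)\\
&\ge\frac34a_kr-\frac14a_kr-\frac{5\cdot2^{49}\,r}{\lambda}\ge\Big(\frac12-\frac5{32}\Big)a_kr>0 .
\end{align*}
This contradiction completes the proof.
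\end{proof}

\appendix
\section{The Theorem of Sums}

As in \cite{LS3} and \cite{GS}, the idea is to replace $u$ and $v$ by sup-convolutions whose kernels solve the rough part of the equation, and then to use the classical parabolic Theorem of Sums. The kernels are not translation invariant here, and we handle this with envelopes of quadratic functions.

Let $\mathcal P^{2,+}$ denote parabolic superjets, and $\oline{\mathcal P}^{2,+}$ their closures. We use the following case of \cite[Theorem 8.3]{CIL}. Let $U$ and $V$ be upper-semicontinuous near $(0,\hat t)$, and suppose that
\[
U(\xi,t)+V(\zeta,t)-\nu|\xi-\zeta|^2-bt
\]
has a local maximum at $(0,0,\hat t)$. Suppose also that, in a fixed neighborhood of $(0,\hat t)$, the time components of the superjets of $U$ and $V$ are bounded above whenever the other components and the function values are bounded. Then there are $(b_1,0,X)\in\oline{\mathcal P}^{2,+}U(0,\hat t)$ and $(b_2,0,-Y)\in\oline{\mathcal P}^{2,+}V(0,\hat t)$ such that $b_1+b_2=b$ and $X,Y$ satisfy the matrix inequality of Lemma \ref{L:sums}.

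\begin{proof}[Proof of Lemma \ref{L:sums}]
\emph{Step 1: the kernels.} Add a constant to $\Phi$ so that $\Phi(\hat x,\hat y,\hat t)=u(\hat x,\hat t)-v(\hat y,\hat t)$. Write $x'=x-\hat x$ and $y'=y-\hat y$, and define
\begin{align*}
\phi_\xi(x)&=u(\hat x,\hat t)+p\cdot x'+\tfrac\eta2|x'|^2+4\nu|x'-\xi|^2,&G_\xi(\cdot,t)&=S(t,\hat t)\phi_\xi,\\
\tilde\phi_\zeta(y)&=v(\hat y,\hat t)+q\cdot y'-\tfrac\eta2|y'|^2-4\nu|y'-\zeta|^2,&\tilde G_\zeta(\cdot,t)&=S(t,\hat t)\tilde\phi_\zeta,
\end{align*}
and
\[
\Gamma_{\xi,\zeta}(x,y,t)=G_\xi(x,t)-\tilde G_\zeta(y,t)+\nu|\xi-\zeta|^2-\Phi(x,y,t).
\]
Fix a small $r>0$, and let $K=\oline B_r(\hat x)\times\oline B_r(\hat y)$. The bound on $D^2\Phi$ and the Cauchy--Schwarz inequality give, on $K$,
\[
\Gamma_{\xi,\zeta}(x,y,\hat t)\ge4\nu|x'-\xi|^2+\nu|\xi-\zeta|^2+4\nu|\zeta-y'|^2-\tfrac\nu2|x'-y'|^2\ge0 .
\]
In particular, $\Gamma_{0,0}(x,y,\hat t)\ge3\nu(|x'|^2+|y'|^2)$, with equality at $(\hat x,\hat y)$. Hence, for $(\xi,\zeta,t)$ near $(0,0,\hat t)$ with $t\le\hat t$, the minimum of $\Gamma_{\xi,\zeta}(\cdot,t)$ over $K$ is attained in the interior. By Lemma \ref{L:min}, it is nonnegative. Thus, for such $(\xi,\zeta,t)$ and all $(x,y)\in K$,
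\begin{equation}\label{E:split}
(u-G_\xi)(x,t)+(\tilde G_\zeta-v)(y,t)\le\nu|\xi-\zeta|^2+b(t-\hat t).
\end{equation}
The lower bound on $\Gamma_{0,0}$ also gives
\begin{equation}\label{E:strict}
u(x,\hat t)-\phi_0(x)\le-3\nu|x'|^2,\qquad\tilde\phi_0(y)-v(y,\hat t)\le-3\nu|y'|^2\quad\text{on }K.
\end{equation}

Put $c=\nu r^2$. For $t\le\hat t$, define
\[
U(\xi,t)=\max\Big\{-c,\max_{\oline B_r(\hat x)}(u-G_\xi)(\cdot,t)\Big\},\quad V(\zeta,t)=\max\Big\{-c,\max_{\oline B_r(\hat y)}(\tilde G_\zeta-v)(\cdot,t)\Big\},
\]
and set $U=V=-c$ for $t>\hat t$, even if $\hat t=T$. These functions are upper-semicontinuous and vanish at $(0,\hat t)$. By \eqref{E:split}, $U+V-\nu|\xi-\zeta|^2-bt$ has a local maximum at $(0,0,\hat t)$; where $U$ or $V$ equals $-c$, this follows from upper semicontinuity. By \eqref{E:strict}, there is a neighborhood $\mathcal N$ of $(0,\hat t)$ in which, whenever $U>-c$, every maximizer in the definition of $U$ lies in $B_r(\hat x)$.

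\emph{Step 2: the inequality satisfied by $U$.} Let $(a,\pi,Z)\in\mathcal P^{2,+}U(\xi_0,t_0)$, with $(\xi_0,t_0)\in\mathcal N$. If $U(\xi_0,t_0)=-c$, then $U$ has a minimum there, and $a=0$. Otherwise $t_0\le\hat t$; let $x_0$ be a maximizer. Take any $Z'>Z$ with $Z'\ge-7\nu I$, and put
\[
\Theta(\xi)=U(\xi_0,t_0)+\pi\cdot(\xi-\xi_0)+\tfrac12Z'(\xi-\xi_0)\cdot(\xi-\xi_0).
\]
By the definition of the jet, there is a $C^1$ function $\psi$ with $\psi(t_0)=0$ and $\psi'(t_0)=a$ such that $U\le\Theta+\psi$ near $(\xi_0,t_0)$. Hence
\begin{equation}\label{E:touch}
u(x,t)\le G_\xi(x,t)+\Theta(\xi)+\psi(t)
\end{equation}
for $(x,\xi,t)$ near $(x_0,\xi_0,t_0)$ with $t\le t_0$, and equality holds at that point.

The quadratic function $\xi\mapsto\phi_\xi(x)+\Theta(\xi)$ is strictly convex, and its minimizer $\xi(x)$ is affine in $x$. Its minimum value $\oline\phi(x)$ is quadratic in $x$, with
\[
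D^2\oline\phi=\eta I+Z'\Big(I+\frac{Z'}{8\nu}\Big)^{-1}\le\eta I+Z',\qquad|D^2\oline\phi|\le\eta+56\nu .
\]
After shrinking $\mathcal N$, independently of the jet and of $Z'$, the solution $\Psi=S(t,\hat t)\oline\phi$ is therefore defined for all relevant times.

At any point $x_1$, the functions $\oline\phi$ and $\phi_{\xi(x_1)}+\Theta(\xi(x_1))$ have the same value and gradient, so they issue the same characteristic. Consequently,
\begin{equation}\label{E:envelope}
\Psi(x,t)=G_\xi(x,t)+\Theta(\xi)\quad\text{for }\xi=\xi(x_1),\text{ where $x_1$ is the $\Psi$-foot of }(x,t).
\end{equation}
This $\xi$ depends continuously on $(x,t)$, and it equals $\xi_0$ at $(x_0,t_0)$. To see the latter, note that, by \eqref{E:touch}, $\xi_0$ is a critical point of $G_\xi(x_0,t_0)+\Theta(\xi)$. By \eqref{E:param}, it is then a critical point of $\phi_\xi(x_1)+\Theta(\xi)$, where $x_1$ is the $G_{\xi_0}$-foot of $(x_0,t_0)$. So $\xi_0=\xi(x_1)$, and $x_1$ is also the $\Psi$-foot.

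By \eqref{E:touch} and \eqref{E:envelope}, $u-\Psi-\psi$ has a local maximum at $(x_0,t_0)$ relative to $\{t\le t_0\}$, and $D\Psi=DG_{\xi_0}$ there. Lemma \ref{L:onesided}, \eqref{E:hessian}, and ellipticity now give
\begin{equation}\label{E:jet}
a\le F\big(Z'+\eta I+C'\theta(\hat t-t_0)I,\ DG_{\xi_0}(x_0,t_0),\ u(x_0,t_0),\ x_0,\ t_0\big),
\end{equation}
where $C'$ depends only on $d$, $\nu$, and $\eta$.

\emph{Step 3: conclusion.} We have $u(x_0,t_0)=U(\xi_0,t_0)+G_{\xi_0}(x_0,t_0)$. So \eqref{E:jet}, with $Z'=(|Z|+1)I$, shows that $a$ is bounded above when $Z$ and $U$ are bounded. The same holds for $V$, by symmetry. The classical Theorem of Sums therefore provides $b_1$, $b_2$, $X$, and $Y$.

Choose $(a_n,\pi_n,Z_n)\in\mathcal P^{2,+}U(\xi_n,t_n)$ converging to $(b_1,0,X)$, with $(\xi_n,t_n)\to(0,\hat t)$ and $U(\xi_n,t_n)\to0$. By \eqref{E:strict} and upper semicontinuity, the corresponding maximizers satisfy $x_n\to\hat x$. Hence $u(x_n,t_n)\to u(\hat x,\hat t)$ and $DG_{\xi_n}(x_n,t_n)\to p$. Since $X\ge-6\nu I$, we may use \eqref{E:jet} with $Z'=Z_n+n^{-1}I$ for large $n$. In the limit,
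\[
b_1\le F(X+\eta I,p,u(\hat x,\hat t),\hat x,\hat t).
\]
The symmetric argument gives $b_2\le-F(Y-\eta I,q,v(\hat y,\hat t),\hat y,\hat t)$. Adding the two inequalities proves the lemma.
\end{proof}

\end{document}
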